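\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wV}{\widetilde V}
\allowdisplaybreaks

\title{Partial Regularity in Mean Field Type Control with Local Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the cost in a mean field type control problem depends pointwise on the density $m$, the Hamilton--Jacobi--Bellman (HJB) equation contains an unbounded term of order $m^\alpha$. For a general Hamiltonian, classical solutions are known only when $\alpha$ is below a threshold of order $1/n$, where $n$ is the dimension; see Cirant--Goffi (2021). We prove a regularity theorem which holds for every $\alpha>0$, every dimension, every horizon and every growth exponent $\gamma\in(1,2]$ of the Hamiltonian. For convex costs, the optimal density and the solution of the HJB equation are classical outside a compact set whose parabolic Hausdorff measure of dimension $n-\gamma'(1+1/\alpha)$ is zero, where $\gamma'=\gamma/(\gamma-1)$. This set has codimension greater than four, and it is empty when that dimension is not positive. The optimal state almost surely avoids it, and the problem has an optimal feedback control in the strong formulation. Without convexity in $m$, we construct a solution which is classical outside a compact set of codimension at least $\gamma'(1+1/\alpha)$. The results apply equally to viscous mean field games with local coupling.
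\end{abstract}

\section{Introduction}

In a mean field type control (MFTC) problem \cite{BFY}, one steers a diffusion so as to minimize a cost which depends on its law. Optimality is expressed by a Hamilton--Jacobi--Bellman (HJB) equation for a function $V$, whose gradient gives the feedback, together with the Fokker--Planck (FP) equation for the law $m$. The same system describes mean field games \cite{LL}. Bensoussan, Huang and Yam \cite{BHY} propose to treat the HJB equation as the central object, and to solve it by the variational methods for quasi-linear parabolic equations under as little regularity as possible. They assume that the functional derivative of the cost has bounds which do not depend on $m$. Their \textit{a priori} estimates on $V$ therefore need no information on the law.

This assumption excludes the basic model of aversion to crowding, where the cost is of order $\int m^{1+\alpha}dx$. On the $n$-dimensional torus, the equations then read
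\begin{equation}\label{system}
\left\{\begin{aligned}
&-\partial_sV-\Delta V=H(s,x,DV)+f(s,x,m),&& V(T)=h,\\
&\partial_sm-\Delta m+\dv\big(m\,D_pH(s,x,DV)\big)=0,&& m(0)=m_0,
\end{aligned}\right.
\end{equation}
where $-H$ grows like $|p|^\gamma$ and $f$ grows like $m^\alpha$. A bound on $DV$ now requires a bound on $m$, and conversely. For increasing $f$, weak solutions exist and are unique for every $\alpha$; see Lasry--Lions \cite{LL}, Porretta \cite{Por} and Cardaliaguet--Graber--Porretta--Tonon \cite{CGPT}. They are smooth for the purely quadratic Hamiltonian, thanks to the Hopf--Cole transform \cite{CLLP}. For other Hamiltonians, classical solutions have been obtained under restrictions on $\alpha$ in \cite{GPS,BBF,CG}. For $1+\frac1{n+1}<\gamma\le2$ and $n\geq3$, Cirant and Goffi \cite{CG} require
\begin{equation}\label{CGrange}
\alpha<\frac{\gamma'\,n}{(n-2)(n+2-\gamma')},\qquad \gamma':=\frac{\gamma}{\gamma-1},
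\end{equation}
and they state the case of unrestricted $\alpha$ as an open question. For the stationary problem, Goffi and Pediconi \cite{GP} reach $\alpha<\gamma'/(n-2-\gamma')$; see also \cite{Gof,Kong} for recent work. These results use global estimates which make $f(m)$ integrable enough for the regularity theory of the HJB equation. For larger $\alpha$ such estimates are too weak at small scales. To our knowledge, it was not known in that case whether the solution is regular near even one point.

The objective of this article is a regularity theory with no restriction on $\alpha$, $n$ or $T$. Let $1<\gamma\le2$, and let $\PP^\ell$ be the parabolic Hausdorff measure, for which space-time has dimension $n+2$. For convex costs, we prove in Theorems~\ref{thm:main} and \ref{thm:convex} that the solution of the MFTC problem is classical outside a compact set $\Sigma\subset[0,T]\times\T$ with
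\begin{equation}\label{introdim}
\PP^{\,n-\gamma'(1+1/\alpha)}(\Sigma)=0.
\end{equation}
In particular, $\Sigma$ is empty when $\alpha(n-\gamma')\le\gamma'$. This range is larger than \eqref{CGrange} for $\gamma<2$, and it adds the endpoint for $\gamma=2$. At each point of $\Sigma$, the density concentrates at least at the rate dictated by the scaling of \eqref{system}, along a sequence of scales. Theorem~\ref{thm:feedback} shows that the optimal state never meets $\Sigma$, so that the optimal control is a feedback which is regular along almost every trajectory. Theorem~\ref{thm:main} needs no monotonicity of $f$; it then gives a solution of \eqref{system} with the exponent in \eqref{introdim} increased by $2$. We do not treat $\gamma>2$, and we make no claim that the exponent in \eqref{introdim} is optimal.

The plan of the proof is that of Caffarelli--Kohn--Nirenberg \cite{CKN} for the Navier--Stokes equations, in the compactness form of Lin \cite{Lin}. The main point is a decay estimate for the forward--backward system (Proposition~\ref{prop:decay}). If $V-\inf V$ and $m^\alpha$ are small in $L^1$ on a cylinder, then very little mass is transported by the drift. Hence $m$ is nearly a subsolution of the heat equation, and it cannot concentrate at the next scale. This argument uses only that $m$ is a \emph{subsolution} of the FP equation, so we can regularize \eqref{system} by removing mass where the density is large. We borrow the energy identity of \cite{LL}, the device of testing the HJB equation with powers of $V$ from \cite{CGPT}, an argument from Moser's proof of the Harnack inequality \cite{Mos}, and the method of regularity by duality \cite{San,GM}.

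Section~\ref{sec:basics} collects standard tools, and Section~\ref{sec:problem} formulates the control problem. The local \textit{a priori} estimates are proved in Section~\ref{sec:local}. In Section~\ref{sec:solution} we construct the solution and its singular set. In Section~\ref{sec:control} we return to the control problem, prove \eqref{introdim} and obtain the optimal feedback.

\section{Basics of Parabolic Potential Theory}\label{sec:basics}

\subsection{Cylinders and Hausdorff Measures}

For $z=(s,x)$ we set $|z|:=\max(|s|^{1/2},|x|)$. The balls of this metric are the cylinders $Q_r(z):=(s-r^2,s+r^2)\times B_r(x)$, which extend to both sides in time. We write $Q_r:=Q_r(0)$. For $\ell>0$, $\PP^\ell(A)=0$ means that $A$ can be covered by cylinders $Q_{r_i}(z_i)$ with $\sum_ir_i^\ell$ arbitrarily small. For $\ell\le0$, it means that $A$ is empty. The next lemma is a standard consequence of Vitali's covering lemma; see \cite{CKN}.

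\begin{lemma}\label{lem:cover}
If $\varphi$ is integrable and $\ell<n+2$, then
\[
\PP^\ell\Big(\Big\{z:\ \limsup_{r\to0}r^{-\ell}\int_{Q_r(z)}|\varphi|>0\Big\}\Big)=0.
\]
\end{lemma}

\subsection{Heat Potentials}

Let $\LL:=-\partial_s-\Delta$, and let $\Gamma$ be the heat kernel, extended by zero to negative times. If $\chi$ is a cut-off function equal to $1$ near $z$, then
\begin{equation}\label{repr}
w(z)=\int\Gamma_z\,\chi\,\LL w+\int w\,\big(\Gamma_z\Delta\chi+2D\Gamma_z\cdot D\chi-\Gamma_z\partial_s\chi\big),\qquad \Gamma_z:=\Gamma(\cdot-z).
\end{equation}
We have $\Gamma(z)\le C|z|^{-n}$ and $|D\Gamma(z)|\le C|z|^{-n-1}$, so we introduce
\[
\II_j\varphi(z):=\int|z-z'|^{j-n-2}|\varphi(z')|\,dz',\qquad j=1,2.
\]
By Young's inequality, on $Q_1$ these operators are bounded from $L^p$ to $L^p$ for every $p\ge1$, from $L^1$ to $L^{(n+3)/(n+2)}$, and from $L^{n+3}$ to $L^\infty$. Formula \eqref{repr} and its time reversal give the following facts.

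\begin{lemma}\label{lem:heat}
Let $0<r<R\le1$, let $\mathcal M$ be either $\LL$ or $\partial_s-\Delta$, and let $w,\varphi,\psi\in L^1(Q_R)$ be extended by zero. With $C=C(n,r,R)$:
\begin{itemize}
\item[(i)] If $\mathcal Mw\le\varphi+\dv\psi$ in $Q_R$, then $w\le C(\|w\|_{L^1}+\II_2\varphi+\II_1\psi)$ a.e.\ in $Q_r$.
\item[(ii)] If $\mathcal Mw=\varphi$ in $Q_R$, then $|Dw|\le C(\|w\|_{L^1}+\II_1\varphi)$ a.e.\ in $Q_r$. A family of such functions with $\|w\|_{L^1}+\|\varphi\|_{L^1}$ bounded is relatively compact in $L^1(Q_r)$.
\end{itemize}
\end{lemma}

\section{Mean Field Control Problem}\label{sec:problem}

\subsection{Setting of the Problem}

Let $\T$ be a flat torus and $\OO:=[0,T]\times\T$. Throughout, we fix
\[
1<\gamma\le2,\qquad \gamma'=\frac\gamma{\gamma-1}\ge2,\qquad \alpha>0,\qquad q:=1+\frac1\alpha,\qquad q'=1+\alpha=\alpha q.
\]
The state follows $dX_s=v_s\,ds+\sqrt2\,dw_s$, where $X_0$ has density $m_0$, $w$ is an independent Wiener process and $v_\cdot$ is an adapted control. Any constant invertible diffusion matrix reduces to this one by a linear change of variables. If $m(s,\cdot)$ is the density of $X_s$, the cost is
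\begin{equation}\label{cost0}
\mathbb E\Big[\int_0^Tl(s,X_s,v_s)\,ds+h(X_T)\Big]+\int_\OO F(s,x,m),\qquad F(s,x,m):=\int_0^mf(s,x,\mu)\,d\mu.
\end{equation}
The Hamiltonian is $H(s,x,p):=\inf_{v\in\R^n}\{l(s,x,v)+p\cdot v\}$. The following assumptions are always in force.

\begin{assumption}[on $l$]\label{as:l}
The function $l$ is continuous on $\OO\times\R^n$ and strictly convex in $v$, and for some $c>0$,
\[
c^{-1}|v|^{\gamma'}-c\le l(s,x,v)\le c\,(1+|v|^{\gamma'}).
\]
The functions $H$ and $D_pH$ are locally H\"older continuous.
\end{assumption}

\begin{assumption}[on $f$]\label{as:f}
The function $f$ is locally H\"older continuous on $\OO\times[0,\infty)$, and
\[
c^{-1}m^\alpha-c\le f(s,x,m)\le c\,(1+m^\alpha).
\]
\end{assumption}

\begin{assumption}[on $h$ and $m_0$]\label{as:data}
The functions $h$ and $m_0$ are smooth, and $m_0$ is a positive probability density.
\end{assumption}

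The model case is $H=-|p|^\gamma/\gamma$ and $f=m^\alpha$. Convexity of $F$ will be assumed only in Section~\ref{sec:control}.

\subsection{The Hamiltonian and the Admissible Pairs}

The infimum defining $H$ is attained at $\widehat v=D_pH(s,x,p)$. Since $-p$ is a subgradient of $l$ at $\widehat v$, we have $|p|\le C(1+|\widehat v|^{\gamma'-1})$. Assumption~\ref{as:l} therefore gives
\begin{equation}\label{Hbounds}
\begin{gathered}
-C(1+|p|^\gamma)\le H\le C-C^{-1}|p|^\gamma,\qquad |\widehat v|^{\gamma'}\le C(1+|p|^\gamma),\\
H-p\cdot\widehat v=l(s,x,\widehat v)\ge C^{-1}|p|^\gamma-C.
\end{gathered}
\end{equation}

We call $(m,v)$ an \emph{admissible pair} if $s\mapsto m(s)$ is a weakly continuous curve of probability measures starting from $m_0$, with a density satisfying $\int_\OO(m^{1+\alpha}+m|v|^{\gamma'})<\infty$, and if $\partial_sm-\Delta m+\dv(mv)=0$ in the sense of distributions. Its cost is
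\[
J(m,v):=\int_\OO\big[m\,l(s,x,v)+F(s,x,m)\big]+\int_{\T}h\,dm(T).
\]
A control with finite cost defines an admissible pair through $v(s,x):=\mathbb E[v_s|X_s=x]$. By Jensen's inequality, $J(m,v)$ is at most \eqref{cost0}.

\section{Local Study of the HJB Equation}\label{sec:local}

\subsection{A Scale Invariant Class}

We keep from \eqref{system} only a few inequalities. Fix $\Lambda\ge1$. In this section, constants depend only on $(n,\gamma,\alpha,\Lambda)$, unless a subscript indicates otherwise. We denote by $W^{1,2}_p$ the space of functions $V$ with $V,\partial_sV,DV,D^2V\in L^p$.

\begin{definition}
The class $\mathcal S(Q)$ consists of the quadruples $(V,m,v,\kappa)$ with the following properties: $V\in W^{1,2}_p(Q)$ for all $p<\infty$; $m\ge0$ and $v$ are bounded and measurable on $Q$; $\kappa\ge0$ is a constant; and, with $g:=\kappa+m^\alpha$,
\begin{align}
&-\Lambda|DV|^\gamma\le\LL V\le\Lambda g-\Lambda^{-1}|DV|^\gamma,\qquad |v|^{\gamma'}\le\Lambda(g+|DV|^\gamma)\quad\text{a.e.},\label{S1}\\
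&\LL V-v\cdot DV\ge\Lambda^{-1}(g+|DV|^\gamma)\quad\text{a.e.\ on }\{m^\alpha>\kappa\},\label{S2}\\
&\partial_sm-\Delta m+\dv(mv)\le0\quad\text{in the sense of distributions.}\label{S3}
\end{align}
\end{definition}

No estimate below depends on the $W^{1,2}_p$ or $L^\infty$ norms in this definition. For $Q_r(z)\subset Q$, let $\pi(s,x):=z+(r^2s,rx)$ and
\[
V_{z,r}:=r^{\gamma'-2}\Big(V\circ\pi-\inf_{Q_r(z)}V\Big),\quad m_{z,r}:=r^{\gamma'/\alpha}m\circ\pi,\quad v_{z,r}:=r\,v\circ\pi,\quad \kappa_{z,r}:=r^{\gamma'}\kappa.
\]
This quadruple belongs to $\mathcal S(Q_1)$ with the same $\Lambda$, and $g_{z,r}=r^{\gamma'}g\circ\pi$. We measure it by
\[
G(z,r):=\int_{Q_1}g_{z,r},\qquad \omega(z,r):=\int_{Q_1}(V_{z,r}+g_{z,r}),\qquad E(z,r):=\int_{Q_1}\big(V_{z,r}^{\gamma q}+g_{z,r}^q+g_{z,r}^{1/\alpha}\big).
\]
By H\"older's inequality, and since $\gamma'\ge2$,
\begin{equation}\label{trivial}
\omega\le C\big(E^{1/(\gamma q)}+E^{1/q}\big),\qquad E(z',\lambda r)\le\lambda^{-n-2}E(z,r)\quad\text{if }Q_{\lambda r}(z')\subset Q_r(z).
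\end{equation}
An element of $\mathcal S(Q_1)$ is \emph{normalized} if $\inf_{Q_1}V=0$. In that case $G$, $\omega$ and $E$ stand for the values at $(z,r)=(0,1)$.

\subsection{\textit{A Priori} Estimate on the Large Values of $V$}

\begin{lemma}\label{lem:tail}
Every normalized element satisfies
\begin{equation}\label{L1}
\sup_{|s|<(7/8)^2}\int_{B_{7/8}}V(s,x)\,dx+\int_{Q_{7/8}}\big(|DV|^\gamma+|v|^{\gamma'}+|\LL V|\big)\le C\omega.
\end{equation}
Moreover, there is a constant $C_1$ such that, for all $k>C_1\omega$,
\begin{equation}\label{tail}
\int_{Q_{1/2}\cap\{V>k\}}V^{\gamma q}\le C\Big(\frac\omega k\Big)^{\gamma/n}E.
\end{equation}
\end{lemma}

\begin{proof}
We multiply the upper bound for $\LL V$ in \eqref{S1} by a cut-off function equal to $1$ on $Q_{7/8}$, and integrate over $(s,1)\times B_1$. This bounds the first two terms in \eqref{L1}. The other two are then bounded by \eqref{S1}.

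By Lemma~\ref{lem:heat}-(i), $V\le C_0\omega+C\II_2g$ in $Q_{3/4}$. Hence $U:=(V-C_0\omega)_+$ satisfies $\|U\|_{L^q(Q_{3/4})}\le CE^{1/q}$. Let $a:=\gamma(q-1)$, so that $aq'=\gamma q$. By H\"older's inequality,
\[
\int_{Q_{3/4}}(g+U)\,U^a\le CE^{1/q}E^{1/q'}=CE.
\]
By convexity, $\LL(U^{a+1})\le(a+1)U^a\LL V$ in the sense of distributions. We insert \eqref{S1} and test with a cut-off function supported in $Q_{3/4}$. This gives
\begin{equation}\label{gradU}
\int_{Q_{1/2}}|D(U^q)|^\gamma=q^\gamma\int_{Q_{1/2}}U^a|DU|^\gamma\le C\int_{Q_{3/4}}(gU^a+U^{a+1})\le CE.
\end{equation}
Let $C_1\ge4C_0$ and $Z:=(U^q-(k/2)^q)_+$. On $\{V>k\}$ we have $U\ge3V/4$, and so $V^q\le CZ$. By \eqref{L1}, for each $s$ the set $\{Z(s,\cdot)>0\}\cap B_{1/2}$ has measure at most $C\omega/k$. This is less than $|B_{1/2}|/2$ if $C_1$ is large. The Sobolev--Poincar\'e and H\"older inequalities then give
\[
\int_{B_{1/2}}Z^\gamma\,dx\le C\Big(\frac\omega k\Big)^{\gamma/n}\int_{B_{1/2}}|DZ|^\gamma\,dx.
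\]
Integrating in $s$ and using \eqref{gradU}, we obtain \eqref{tail}.
\end{proof}

\subsection{\textit{A Priori} Estimate on the Concentration of $m$}

We write $o(1)$ for a quantity which tends to $0$ with $\omega$, uniformly over all normalized elements. We stress that $E$ is not assumed to be small.

\begin{lemma}\label{lem:m}
For every normalized element with $\omega\le1$, and every $\theta\le1/4$,
\[
\int_{Q_\theta}\big(g^q+g^{1/\alpha}\big)\le\big(C\theta^{n+2}+o(1)\big)E.
\]
\end{lemma}

\begin{proof}
We shall use that $\kappa^q+\kappa^{1/\alpha}+\int_{Q_1}(m+m^{q'})\le CE$.

\emph{Step 1: a local energy inequality.} Let $\eta=\chi^j$, where $\chi$ is a cut-off function supported in $Q_{7/8}$ and $j\ge\gamma'$ is an integer. We test \eqref{S3} with $\eta V\ge0$ to get
\[
\int\eta\,m\,(\LL V-v\cdot DV)\le\int m\big[V(\partial_s\eta+\Delta\eta+v\cdot D\eta)+2DV\cdot D\eta\big].
\]
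Using \eqref{S2} where $m^\alpha>\kappa$, and \eqref{S1} elsewhere, we have
\[
m\,(\LL V-v\cdot DV)\ge(\Lambda^{-1}m-C\kappa^{1/\alpha})(g+|DV|^\gamma)\quad\text{a.e.}
\]
By Young's inequality and \eqref{S1}, $V|v||D\eta|\le\frac1{2\Lambda}\eta\,(g+|DV|^\gamma)+C_\eta V^\gamma$. Together with \eqref{L1}, this yields
\begin{equation}\label{energy}
\int\eta\,m\,(g+|DV|^\gamma)\le C_\eta\int_{\operatorname{supp}\eta}m\,(V+V^\gamma)+C\int m|DV||D\eta|+C\omega E.
\end{equation}
Take $\eta=1$ on $Q_{3/4}$. For any $\lambda>0$ we have $|DV||D\eta|\le\lambda\eta|DV|^\gamma+C_\lambda$, and also $mV^\gamma\le m^{q'}+V^{\gamma q}$. Choosing $\lambda$ small, we find
\begin{equation}\label{kinetic}
\int_{Q_{3/4}}m\,\big(|DV|^\gamma+|v|^{\gamma'}\big)\le CE.
\end{equation}
In particular $\|mv\|_{L^1(Q_{3/4})}\le CE$. Lemma~\ref{lem:heat}-(i), applied to \eqref{S3}, then gives
\begin{equation}\label{mLp}
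\|m\|_{L^{(n+3)/(n+2)}(Q_{1/2})}\le CE.
\end{equation}

\emph{Step 2: the error terms are small compared with $E$.} Let $Z:=|DV|+|v|$ and $0<\lambda<1$. Then
\[
mZ\le\lambda m+\lambda^{-1}m\,\mathbf 1_{\{Z>\lambda\}}+\lambda^{\gamma-1}mZ^\gamma.
\]
By \eqref{L1}, the set $\{Z>\lambda\}\cap Q_{1/2}$ has measure at most $C_\lambda\omega$. Since $\gamma\le\gamma'$, \eqref{kinetic} and \eqref{mLp} give
\[
\int_{Q_{1/2}}mZ\le\big(C\lambda^{\gamma-1}+C_\lambda\,\omega^{1/(n+3)}\big)E.
\]
Next, $V+V^\gamma\le2\lambda+2\lambda^{1-\gamma}V^\gamma\mathbf 1_{\{V>\lambda\}}$. If $C_1\omega<\lambda$, H\"older's inequality and \eqref{tail} give
\[
\int_{Q_{1/2}}m\,(V+V^\gamma)\le\big(C\lambda+C_\lambda\,\omega^{\gamma/(nq)}\big)E.
\]
As $\lambda$ is arbitrary, both integrals are $o(1)E$.

\emph{Step 3: conclusion.} We apply \eqref{energy} again, with $\eta=1$ on $Q_{1/4}$ and $\eta$ supported in $Q_{1/2}$. By Step 2, $\int_{Q_{1/4}}m^{1+\alpha}\le o(1)E$. By Lemma~\ref{lem:heat}-(i) and Step 2,
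\[
\int_{Q_\theta}m\le C\theta^{n+2}\|m\|_{L^1(Q_{1/2})}+C\|mv\|_{L^1(Q_{1/2})}\le\big(C\theta^{n+2}+o(1)\big)E.
\]
It remains to note that $g^q+g^{1/\alpha}\le C(\kappa^q+\kappa^{1/\alpha}+m^{1+\alpha}+m)$.
\end{proof}

\subsection{Decay and Local Boundedness}

\begin{proposition}\label{prop:decay}
There exist $\theta\in(0,1/8]$ and $\eps_1>0$ such that, for every element of $\mathcal S(Q_r(z))$,
\[
\omega(z,r)\le\eps_1\quad\Longrightarrow\quad E(z,\theta r)\le\tfrac12E(z,r).
\]
\end{proposition}

\begin{proof}
Consider any sequence of normalized elements with $\omega_j\to0$ and $E_j>0$. We show that along a subsequence, for every $\theta\le1/8$,
\begin{equation}\label{goal}
\limsup_{j\to\infty}E_j(0,\theta)/E_j\le C\theta^\beta,
\end{equation}
where $C$ and $\beta>0$ depend neither on $\theta$ nor on the sequence. Once $\theta$ is fixed with $C\theta^\beta<1/2$, the proposition follows by contradiction and rescaling. By definition,
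\[
E_j(0,\theta)=\theta^{-n-2}\int_{Q_\theta}\Big[\theta^{(\gamma'-2)\gamma q}\big(V_j-\inf_{Q_\theta}V_j\big)^{\gamma q}+\theta^{\gamma'q}g_j^q+\theta^{\gamma'/\alpha}g_j^{1/\alpha}\Big].
\]
By Lemma~\ref{lem:m}, the last two terms contribute at most $C\theta^{\gamma'/\alpha}$ to \eqref{goal}. We now estimate the first term.

Let $\delta_j:=E_j^{1/(\gamma q)}$ and $W_j:=V_j/\delta_j$. Then $\|W_j\|_{L^{\gamma q}(Q_1)}\le1$, and
\begin{equation}\label{gsmall}
\|g_j\|_{L^1(Q_1)}\le\min(\omega_j,C\delta_j^\gamma)\le C\omega_j^{1/\gamma'}\delta_j.
\end{equation}
In particular $\omega_j\le C\delta_j$. By \eqref{L1}, $\LL W_j$ is bounded in $L^1(Q_{7/8})$. By \eqref{tail} with $k$ a large multiple of $\delta_j$, the functions $W_j^{\gamma q}$ are uniformly integrable on $Q_{1/2}$. Lemma~\ref{lem:heat}-(ii) thus gives a subsequence such that $W_j\to W\ge0$ in $L^{\gamma q}(Q_{1/2})$. From \eqref{S1} and \eqref{gsmall} we get $\LL W\le0$, and hence $W\le C$ in $Q_{1/4}$.

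If $\gamma<2$, we simply use $\inf_{Q_\theta}V_j\ge0$. The first term then contributes at most $C\theta^{(\gamma'-2)\gamma q}$, and this exponent is positive.

Suppose that $\gamma=2$. If $\delta_j$ stays away from $0$ along a subsequence, then $W=0$, because $\|V_j\|_{L^1}\le\omega_j$. The first term then contributes nothing. Otherwise $\delta_j\to0$, and we set
\[
\phi_j:=\frac{1-e^{-\Lambda V_j}}{\Lambda\delta_j}.
\]
We have $0\le\phi_j\le W_j$ and $\phi_j\to W$ in $L^1(Q_{1/2})$. Moreover, by \eqref{S1},
\[
\LL\phi_j=\delta_j^{-1}e^{-\Lambda V_j}\big(\LL V_j+\Lambda|DV_j|^2\big)\ge0.
\]
Therefore $\LL W=0$, and the oscillation of $W$ on $Q_\theta$ is at most $C\theta$. Lemma~\ref{lem:heat}-(i), applied to $W-\phi_j$, gives
\[
W_j\ge\phi_j\ge W-C\|W-\phi_j\|_{L^1(Q_{1/2})}\quad\text{in }Q_{1/4}.
\]
Thus $\liminf_j\inf_{Q_\theta}W_j\ge\inf_{Q_\theta}W$, and the first term contributes at most $C\theta^{2q}$.
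\end{proof}

From now on, $\theta$ and $\eps_1$ are the constants of Proposition~\ref{prop:decay}.

\begin{proposition}\label{prop:bounded}
There exists $\eps_2>0$ such that, for every element of $\mathcal S(Q_r(z))$,
\[
E(z,r)\le\eps_2\quad\Longrightarrow\quad g+|DV|^\gamma\le(4/r)^{\gamma'}\ \text{ a.e.\ in }Q_{r/4}(z).
\]
\end{proposition}

\begin{proof}
We may take a normalized element with $E\le\eps_2$. For $z\in Q_{1/2}$, \eqref{trivial} gives $E(z,1/2)\le2^{n+2}\eps_2$. If $\eps_2$ is small, this bound on $E$ implies $\omega\le\eps_1$. Proposition~\ref{prop:decay} can therefore be iterated, and we get
\begin{equation}\label{allscales}
E(z,r)\le C\eps_2\qquad\text{for all }z\in Q_{1/2}\text{ and }r\le1/2.
\end{equation}

Let $N:=(g+|DV|^\gamma)^{1/\gamma'}$. This function is multiplied by $r$ under the rescaling. We claim that, if $\eps_2$ is small, then for $z$ and $r$ as in \eqref{allscales},
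\begin{equation}\label{claim}
N\le1/r\ \text{ on }Q_r(z)\quad\Longrightarrow\quad N\le1/(8r)\ \text{ on }Q_{r/2}(z).
\end{equation}
Indeed, after rescaling we have $N\le1$ on $Q_1$. By \eqref{S1}, $m$, $v$ and $\LL V$ are then bounded by a constant $C$. Lemma~\ref{lem:heat} and \eqref{L1} give, on $Q_{1/2}$,
\[
m\le C\|m\|_{L^{n+3}(Q_1)}\le CE^{\frac1{n+3}},\qquad |DV|\le C\omega+C\|\LL V\|_{L^{n+3}(Q_{7/8})}\le C\omega+C\omega^{\frac1{n+3}}.
\]
Also $\kappa^q\le CE$. By \eqref{allscales} and \eqref{trivial}, all these bounds tend to $0$ with $\eps_2$. This proves \eqref{claim}.

Let $\rho(z):=\frac12-|z|$, and let $S<\infty$ be the essential supremum of $\rho N$ on $Q_{1/2}$. Suppose that $S>1$. For $z\in Q_{1/2}$, take $r:=\rho(z)/(2S)$. On $Q_r(z)$ we have $\rho(z)/2\le\rho\le2\rho(z)$, and so $N\le1/r$. By \eqref{claim}, $\rho N\le S/2$ on $Q_{r/2}(z)$. These cylinders cover $Q_{1/2}$, which gives the contradiction $S\le S/2$. Hence $S\le1$, and $N\le4$ on $Q_{1/4}$.
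\end{proof}

\subsection{A Criterion Involving Only the Density}

We now remove the smallness condition on $V$. For $\gamma=2$, this requires the following lemma. Its second step is modeled on Moser's argument \cite{Mos}.

\begin{lemma}\label{lem:good}
Let $\gamma=2$. There exist an integer $j_0\ge1$ and $\delta>0$ such that, with $\vartheta:=\theta^{j_0}$, every normalized element with $G\le\delta$ and $\inf_{Q_\vartheta}V\le\delta$ satisfies $\omega(0,\vartheta)\le\eps_1$.
\end{lemma}

\begin{proof}
Fix $\vartheta\le1/8$, and consider a sequence of normalized elements with $G_j\to0$ and $\inf_{Q_\vartheta}V_j\to0$. Since $G_j(0,\vartheta)\to0$, it is enough to prove that
\begin{equation}\label{goodgoal}
\limsup_{j\to\infty}\frac1{|Q_\vartheta|}\int_{Q_\vartheta}V_j\le C\vartheta,
\end{equation}
with $C$ independent of $\vartheta$ and of the sequence.

\emph{Step 1.} The function $\phi_j:=1-e^{-\Lambda V_j}$ is non-negative and satisfies $\LL\phi_j\ge0$. The Dirichlet heat kernel of $B_1$ is positive and continuous, so the comparison principle gives
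\[
\int_{B_{3/4}}\phi_j(s,x)\,dx\le C_\vartheta\inf_{Q_\vartheta}\phi_j,\qquad 2\vartheta^2\le s<1.
\]
Hence $V_j(s,\cdot)\to0$ in measure on $B_{3/4}$, uniformly for these $s$.

\emph{Step 2.} Let $\zeta$ be the probability density proportional to $(\frac9{16}-|x|^2)_+^2$, and let $y_j(s):=\int\zeta V_j\,dx$. Since $|D\zeta|^2\le C\zeta$, \eqref{S1} and Young's inequality give
\begin{equation}\label{yprime}
y_j'\ge\frac1{2\Lambda}\int\zeta|DV_j|^2dx-A_j,\qquad A_j(s):=C+C\int_{B_1}g_j\,dx.
\end{equation}
For large $j$ we have $\int_{-1}^1A_j\le C$. As the superlevel sets of $\zeta$ are convex, the weighted Poincar\'e inequality \cite[Lemma 3]{Mos} holds:
\begin{equation}\label{poinc}
\int\zeta(V_j-y_j)^2dx\le C\int\zeta|DV_j|^2dx.
\end{equation}
By Step 1, for $s\ge1/2$ and large $j$, the set $\{V_j(s,\cdot)\le1\}$ has $\zeta$-measure at least $1/2$. The left side of \eqref{poinc} is then at least $\frac12(y_j-1)_+^2$. Thus $Y_j(s):=y_j(s)-1-\int_s^1A_j$ satisfies
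\[
Y_j'\ge C^{-1}(Y_j)_+^2\quad\text{on }[1/2,1).
\]
Since $Y_j$ does not blow up before $s=1$, we must have $Y_j(1/2)\le C$, and so $y_j(1/2)\le C$. Integrating \eqref{yprime} over $(s,1/2)$, we bound $y_j(s)$ for $s\le1/2$, as well as $\int_{-1}^{1/2}\int\zeta|DV_j|^2$. By \eqref{poinc}, for large $j$,
\begin{equation}\label{L2}
\|V_j\|_{L^2((-1,1/2)\times B_{1/2})}\le C,
\end{equation}
with $C$ independent of $\vartheta$. Together with Step 1, this shows that $V_j\to0$ in $L^1((2\vartheta^2,1/2)\times B_{1/2})$.

\emph{Step 3.} We apply \eqref{repr} to $V_j$ at $z\in Q_\vartheta$, with $\chi=\chi_1(s)\chi_2(x)$. Here $\chi_1=1$ for $s\le2\vartheta^2$ and $\chi_1=0$ for $s\ge3\vartheta^2$, while $\chi_2=1$ on $B_{1/4}$ and $\chi_2$ is supported in $B_{1/2}$. We then average over $z\in Q_\vartheta$. The term containing $\LL V_j$ is at most $C_\vartheta G_j$, which tends to $0$. The term containing $\partial_s\chi$ tends to $0$ by Step 2. In the other two terms, the heat kernel is evaluated at times at most $4\vartheta^2$ and at distances at least $1/8$, so that $\Gamma_z+|D\Gamma_z|\le C\vartheta$. With \eqref{L2}, this proves \eqref{goodgoal}.
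\end{proof}

The next result is the local criterion. It involves only finitely many scales, so it is stable under convergence of $g$ in $L^1$.

\begin{theorem}\label{thm:local}
There exists $\eps_0>0$ with the following property. For each $M>0$ there is an integer $j_M$ such that, if an element of $\mathcal S(Q_r(z))$ satisfies
\[
E(z,r)\le M\qquad\text{and}\qquad G(z,\theta^jr)\le\eps_0\quad\text{for }0\le j\le j_M,
\]
then $g+|DV|^\gamma\le\varrho^{-\gamma'}$ a.e.\ in $Q_\varrho(z)$, where $\varrho:=\theta^{j_M}r/4$.
\end{theorem}

\begin{proof}
Take a normalized element with $E\le M$ and $G(0,\theta^j)\le\eps_0$ for $0\le j\le k$. The average of $|z-z'|^{-n}$ over $z\in Q_r$ is at most $C\max(r,|z'|)^{-n}$. Hence Lemma~\ref{lem:heat}-(i) gives
\begin{equation}\label{avg}
\frac1{|Q_{\theta^j}|}\int_{Q_{\theta^j}}V\le C_M+C\sum_{i=0}^j\theta^{-in}\int_{Q_{\theta^i}}g\le C_M+C\eps_0\sum_{i=0}^j\theta^{i(2-\gamma')},\qquad 1\le j\le k.
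\end{equation}
Call an index $j<k$ \emph{bad} if $\omega(0,\theta^j)>\eps_1$. We claim that, for $\eps_0$ small, there are at most $C_M+C\eps_0k$ bad indices.

If $\gamma<2$, then \eqref{avg} gives $\omega(0,\theta^j)\le C_M\theta^{j(\gamma'-2)}+C\eps_0$, and the claim follows.

If $\gamma=2$, let $I_j:=\inf_{Q_{\theta^j}}V$. This sequence is non-negative and non-decreasing, and $I_k\le C_M+C\eps_0k$ by \eqref{avg}. Take $\eps_0\le\delta$. By Lemma~\ref{lem:good}, applied at the scale $\theta^{j-j_0}$, a bad index $j\ge j_0$ satisfies $I_j-I_{j-j_0}>\delta$. The claim follows, because $\sum_{j=j_0}^k(I_j-I_{j-j_0})\le j_0I_k$.

We now use \eqref{trivial} at the bad indices and Proposition~\ref{prop:decay} at the others:
\[
E(0,\theta^k)\le2^{-k}\big(2\theta^{-n-2}\big)^{C_M+C\eps_0k}M.
\]
We fix $\eps_0$, independently of $M$, so that $(2\theta^{-n-2})^{C\eps_0}\le3/2$. The right side is then at most $\eps_2$ for some $k=j_M$, and Proposition~\ref{prop:bounded} completes the proof.
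\end{proof}

\section{Solution of the HJB Equation}\label{sec:solution}

\subsection{Approximation by Absorption}

Fix an integer $\nu\ge2$ with $\nu/\alpha>n+2$. For $\eps\in(0,1)$ we consider
\begin{equation}\label{approx}
\left\{\begin{aligned}
&\LL V_\eps=H(s,x,DV_\eps)+f(s,x,m_\eps),&&V_\eps(T)=h,\\
&\partial_sm_\eps-\Delta m_\eps+\dv(m_\eps v_\eps)=-\eps m_\eps^\nu,&&m_\eps(0)=m_0,
\end{aligned}\right.
\end{equation}
where $v_\eps:=D_pH(s,x,DV_\eps)$. From now on, constants may depend on all the data, but not on $\eps$.

\begin{lemma}\label{lem:exist}
System \eqref{approx} has a solution such that $m_\eps>0$, and such that $m_\eps$, $Dm_\eps$, $V_\eps$, $DV_\eps$, $D^2V_\eps$ and $\partial_sV_\eps$ are H\"older continuous on $\OO$.
\end{lemma}

\begin{proof}
Let $W$ and $DW$ be continuous on $\OO$. With the bounded drift $D_pH(s,x,DW)$, the second equation has a unique bounded non-negative weak solution $m$. It is positive and H\"older continuous, and it depends continuously on the drift. Let $\mathcal TW$ solve the linear problem
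\[
\LL(\mathcal TW)=H(s,x,DW)+f(s,x,m),\qquad \mathcal TW(T)=h.
\]
By the $W^{1,2}_p$ estimates, $\mathcal T$ is continuous and compact for the norm $\|W\|_\infty+\|DW\|_\infty$.

Suppose that $W=\tau\mathcal TW$ with $\tau\in[0,1]$. Integrating the equation for $m$ gives $\eps\int_\OO m^\nu\le1$. Thus, for fixed $\eps$, $f(\cdot,m)$ is bounded in $L^p$ with $p=\nu/\alpha>n+2$. By \eqref{Hbounds} and the comparison principle, $W$ is bounded. We now use a classical estimate: if $|\LL W|\le C|DW|^2+\varphi$, $p>n+2$ and the terminal datum is smooth, then $\|W\|_{W^{1,2}_p}$ is bounded in terms of $\|W\|_\infty$, $\|\varphi\|_{L^p}$ and the data. This follows from the H\"older estimate of \cite[Chapter V]{LSU}, the linear $W^{1,2}_p$ estimate and interpolation; see also \cite{CG}. Hence $DW$ is bounded uniformly in $\tau$. The Leray--Schauder theorem gives a fixed point, and Schauder estimates give its regularity.
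\end{proof}

To reach the times $0$ and $T$, we extend this solution to $\OO':=(-1,T+1)\times\T$ within the class $\mathcal S$. Let $K$ be a large constant, and set $\wV_\eps:=V_\eps+K(T+2-s)$ on $\OO$. By \eqref{Hbounds} and Assumption~\ref{as:f}, we have on $\OO$
\begin{align}
C^{-1}m_\eps^\alpha-C\min\big(|DV_\eps|^\gamma,|DV_\eps|^2\big)\le\LL\wV_\eps&\le C(1+m_\eps^\alpha)-C^{-1}|DV_\eps|^\gamma,\label{A1}\\
\LL\wV_\eps-v_\eps\cdot DV_\eps&\ge C^{-1}\big(1+m_\eps^\alpha+|DV_\eps|^\gamma\big).\label{A2}
\end{align}
Outside $\OO$ we set $v_\eps:=0$, and we define the other functions as follows.
\begin{itemize}
\item For $s>T$, we set $m_\eps:=0$ and $\wV_\eps:=h+K(T+2-s)$.
\item For $s<0$, we set $m_\eps:=m_0e^{-Ks}$, and we continue $\wV_\eps$ backward from $s=0$ as the classical solution of $\LL\wV_\eps+|D\wV_\eps|^\gamma=0$.
\end{itemize}
We take $K$ larger than $\|h\|_\infty$, $\|\Delta h\|_\infty$ and $\|\Delta m_0/m_0\|_\infty$, and we put $\kappa:=1+(e^K\|m_0\|_\infty)^\alpha$. The maximum principle gives $\wV_\eps\ge0$. Moreover,
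\begin{equation}\label{inclass}
(\wV_\eps,m_\eps,v_\eps,\kappa)\in\mathcal S(\OO'),\quad\text{with }\Lambda\text{ independent of }\eps.
\end{equation}
Indeed, \eqref{S1} holds on each of the three time intervals, and $\wV_\eps$ is continuous. The set $\{m_\eps^\alpha>\kappa\}$ lies in $\OO$, where \eqref{S2} follows from \eqref{A2}. Finally, \eqref{S3} holds on each interval, $m_\eps$ is continuous at $s=0$, and its jump at $s=T$ is downward. We write $g_\eps:=\kappa+m_\eps^\alpha$.

\begin{lemma}\label{lem:uniform}
We have
\begin{gather}
\sup_s\int_{\T}\wV_\eps(s)\,dx+\int_{\OO'}\big(\wV_\eps^{\gamma q}+g_\eps^q\big)+\int_\OO(1+m_\eps)\big(|DV_\eps|^\gamma+|v_\eps|^{\gamma'}\big)\le C,\label{unif}\\
\int_\OO|\log m_\eps|\le C,\qquad \lim_{\eps\to0}\ \eps\int_\OO m_\eps^\nu=0.\label{absorb}
\end{gather}
\end{lemma}

\begin{proof}
We omit the index $\eps$ on the functions. Integrating the upper bound in \eqref{S1} gives
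\[
\sup_s\int_{\T}\wV(s)\,dx+\int_\OO|DV|^\gamma\le C+C\int_\OO m^\alpha.
\]
We test the equation for $m$ with $\wV\ge0$ and use \eqref{A2}:
\[
\int_\OO m\,(m^\alpha+|DV|^\gamma)\le C\int_{\T}m_0\wV(0)\,dx\le C+C\int_\OO m^\alpha.
\]
By Young's inequality, all terms in \eqref{unif} are bounded, except possibly the one with $\wV^{\gamma q}$. For this term, we multiply the upper bound in \eqref{S1} by $\wV^a$, where $a=\gamma(q-1)$, and integrate:
\[
\int_{\OO'}|D(\wV^q)|^\gamma\le C+C\|g\|_{L^q(\OO')}\|\wV\|_{L^{\gamma q}(\OO')}^a.
\]
For each $s$, we have $\wV(s)\le C$ on half of the torus. Poincar\'e's inequality therefore gives $\|\wV\|_{L^{\gamma q}}^{\gamma q}\le C+C\|\wV\|_{L^{\gamma q}}^a$. Since $a<\gamma q$, this proves \eqref{unif}.

Next, we test the equation for $m$ with $1/m$ and with $1+\log m$. After completing the squares, we get
\begin{align*}
\frac d{ds}\int_{\T}\log m&\ge-\frac14\int_{\T}|v|^2-\eps\int_{\T}m^{\nu-1},\\
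\frac d{ds}\int_{\T}m\log m&\le\frac14\int_{\T}m|v|^2-\eps\int_{\T}m^\nu(1+\log m).
\end{align*}
Recall that $\gamma'\ge2$ and $\eps\int_\OO m^\nu\le1$. The first inequality and $\log m\le m$ give the first bound in \eqref{absorb}. The second inequality gives $\eps\int_\OO m^\nu(\log m)_+\le C$. Hence $\eps\int_\OO m^\nu\le C\eps R^\nu+C/\log R$ for every $R>1$. We let $\eps\to0$ and then $R\to\infty$.
\end{proof}

\subsection{Partial Regularity}

\begin{theorem}\label{thm:main}
Let $n\ge1$, $T>0$, $\alpha>0$ and $1<\gamma\le2$. Under Assumptions~\ref{as:l}--\ref{as:data}, there exist functions $V$ and $m$ and a compact set $\Sigma\subset\OO$ with the following properties.
\begin{itemize}
\item[(i)] The function $V\in L^{\gamma q}(\OO)$ is bounded below, $DV\in L^\gamma(\OO)$, and the HJB equation in \eqref{system} holds in the sense of distributions in $(0,T)\times\T$. With $v:=D_pH(s,x,DV)$, the pair $(m,v)$ is admissible.
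\item[(ii)] On $\OO\setminus\Sigma$, the functions $m$, $Dm$, $V$, $DV$, $D^2V$ and $\partial_sV$ are locally H\"older continuous, $m>0$, and the initial and terminal conditions hold pointwise. If $H$ is smooth and $f$ is smooth for $m>0$, then $V$ and $m$ are $C^\infty$ on $\OO\setminus\Sigma$.
\item[(iii)] We have $\PP^{\,n+2-\gamma'q}(\Sigma)=0$, and, with $\eps_0$ given by Theorem~\ref{thm:local},
\begin{equation}\label{Sigma}
\Sigma=\Big\{z\in\OO:\ \limsup_{r\to0}\,r^{\gamma'-n-2}\int_{Q_r(z)\cap\OO}m^\alpha\ge\eps_0\Big\}.
\end{equation}
\item[(iv)] A point of $(0,T)\times\T$ lies outside $\Sigma$ if and only if $V$ has a finite essential limit there.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the singular set.} The families $m_\eps v_\eps$ and $\eps m_\eps^\nu$ are bounded in $L^1(\OO)$. The heat kernel of $\T$ and its gradient are integrable on $\OO$, so Duhamel's formula shows that $(m_\eps)$ is relatively compact in $L^1(\OO)$. We take a sequence $\eps\to0$ along which $m_\eps\to m$ in $L^1$ and a.e. By \eqref{unif}, $m\in L^{1+\alpha}$, and $g_\eps\to g:=\kappa+m^\alpha$ in $L^1(\OO')$.

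We define $\Sigma$ by \eqref{Sigma}. By H\"older's inequality,
\begin{equation}\label{holder}
\Big(r^{\gamma'-n-2}\int_{Q_r(z)\cap\OO}m^\alpha\Big)^q\le Cr^{\gamma'q-n-2}\int_{Q_r(z)\cap\OO}m^{1+\alpha}.
\end{equation}
Lemma~\ref{lem:cover} now gives (iii). Since $\gamma'q>2$, we have in particular $\PP^n(\Sigma)=0$.

\emph{Step 2: regularity outside $\Sigma$.} Let $z\in\OO\setminus\Sigma$. The constant $\kappa$ and the bounded extension of $m$ do not affect the limit in \eqref{Sigma}. Hence there is a small $r_0$ such that
\[
r^{\gamma'-n-2}\int_{Q_r(z)}g<\eps_0\quad\text{for all }r\le r_0.
\]
By \eqref{unif}, the elements \eqref{inclass} satisfy $E_\eps(z,r_0)\le M$ with $M$ independent of $\eps$. For small $\eps$ they also satisfy $G_\eps(z,\theta^jr_0)\le\eps_0$ for the finitely many indices $j\le j_M$. By Theorem~\ref{thm:local}, $m_\eps$ and $DV_\eps$ are bounded on a fixed neighborhood of $z$ in $\OO$, uniformly in $\eps$.

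In particular $m$ is bounded on this neighborhood, which therefore does not meet $\Sigma$. Thus $\Sigma$ is compact. By \eqref{unif}, $V_\eps$ is bounded there as well. The local linear estimates of \cite[Chapters III and IV]{LSU} apply to \eqref{approx}, up to $s=0$ and $s=T$, because $m_0$ and $h$ are smooth. They give uniform H\"older bounds first on $DV_\eps$ and $m_\eps$, and then on $D^2V_\eps$, $\partial_sV_\eps$ and $Dm_\eps$. Along a subsequence, all these functions converge locally uniformly on $\OO\setminus\Sigma$, and the limit $(V,m)$ solves \eqref{system} on that set.

By \eqref{absorb} and Fatou's lemma, $m>0$ a.e. The strong maximum principle then gives $m>0$ on $\OO\setminus\Sigma$. For smooth $H$ and $f$, we apply Schauder estimates to the two equations in turn. This proves (ii).

\emph{Step 3: the equations hold across $\Sigma$.} The functions $V_\eps$, $DV_\eps$ and $v_\eps$ converge a.e. By \eqref{unif}, $V_\eps$, $DV_\eps$ and $m_\eps v_\eps$ are uniformly integrable, so they converge in $L^1(\OO)$. Fatou's lemma gives the integrability required in (i). In view of \eqref{absorb}, we can pass to the limit in the FP equation. Thus $(m,v)$ is admissible, and $m_\eps(s)\to m(s)$ weakly for every $s\in[0,T]$.

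For the HJB equation, it suffices to show that $DV_\eps\to DV$ in $L^\gamma(\mathcal K)$ for each compact $\mathcal K\subset(0,T)\times\T$. Let $k>\|h\|_\infty+2K$. We multiply the upper bound in \eqref{A1} by $\min((\wV_\eps-k)_+,1)$ and integrate over $\OO$. Using \eqref{unif}, we get
\begin{equation}\label{high}
\int_{\OO\cap\{\wV_\eps>k+1\}}|DV_\eps|^\gamma\le C\int_{\OO\cap\{\wV_\eps>k\}}g_\eps\le Ck^{-1/q'}.
\end{equation}
Next, let $\phi_\eps:=1-e^{-\lambda\wV_\eps}\in[0,1]$, with $\lambda$ a large constant. By the lower bound in \eqref{A1},
\[
\LL\phi_\eps\ge e^{-\lambda\wV_\eps}\big(m_\eps^\alpha+|DV_\eps|^2\big).
\]
We test this inequality with a cut-off function. For $Q_{2r}(z)\subset\OO$ and any constant $b\in[0,1]$, we obtain
\begin{equation}\label{low}
\int_{Q_r(z)}e^{-\lambda\wV_\eps}\big(m_\eps^\alpha+|DV_\eps|^2\big)\le Cr^{-2}\int_{Q_{2r}(z)}|\phi_\eps-b|\le Cr^n.
\end{equation}
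Cover $\Sigma\cap\mathcal K$ by finitely many such cylinders $Q_{r_i}(z_i)$. By \eqref{high} and \eqref{low}, the integral of $|DV_\eps|^\gamma$ over their union is at most $Ck^{-1/q'}+C_k\sum_ir_i^n$. Since $\PP^n(\Sigma)=0$, this can be made arbitrarily small, uniformly in $\eps$. On the rest of $\mathcal K$ the convergence is uniform. This completes the proof of (i).

\emph{Step 4: proof of (iv).} One implication is contained in (ii). Conversely, suppose that $V$ has a finite essential limit at $z$. We let $\eps\to0$ in the first inequality of \eqref{low}, with $b$ the essential limit of $\lim_\eps\phi_\eps$ at $z$. This gives $\int_{Q_r(z)}m^\alpha=o(r^n)$ as $r\to0$. Since $\gamma'\ge2$, it follows that $z\notin\Sigma$.
\end{proof}

\section{From the HJB Equation to Mean Field Type Control}\label{sec:control}

In this section, $V$, $m$, $v$ and $\Sigma$ are those of Theorem~\ref{thm:main}.

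\subsection{Optimality and the Size of the Singular Set}

\begin{assumption}[Convexity]\label{as:convex}
(i) For $m>0$, the function $f$ is continuously differentiable in $m$, and $\partial_mf\ge c^{-1}m^{\alpha-1}$.\\
(ii) The costs are semiconcave in $x$, in the sense that
\begin{align*}
l(s,x+y,v)+l(s,x-y,v)-2l(s,x,v)&\le c\,(1+|v|^{\gamma'})|y|^2,\\
F(s,x+y,m)+F(s,x-y,m)-2F(s,x,m)&\le c\,(1+m^{1+\alpha})|y|^2.
\end{align*}
\end{assumption}

\begin{theorem}\label{thm:convex}
Under Assumptions~\ref{as:l}--\ref{as:data} and \ref{as:convex}, the pair $(m,v)$ is the unique minimizer of $J$, and
\[
\PP^{\,n-\gamma'(1+1/\alpha)}(\Sigma)=0.
\]
In particular, if $\alpha(n-\gamma')\le\gamma'$, then $\Sigma$ is empty and Theorem~\ref{thm:main}-(ii) holds on all of $\OO$.
\end{theorem}

\begin{proof}
We omit the arguments $(s,x)$. By Assumption~\ref{as:convex}-(i) and homogeneity,
\begin{equation}\label{Bregman}
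B(\mu',\mu):=F(\mu')-F(\mu)-f(\mu)(\mu'-\mu)\ge C^{-1}\big|(\mu')^{\frac{1+\alpha}2}-\mu^{\frac{1+\alpha}2}\big|^2,\qquad \mu,\mu'\ge0.
\end{equation}

\emph{Step 1: optimality.} Let $(m',v')$ be an admissible pair for an initial density $m_0'$, possibly different from $m_0$. We test its equation with $V_\eps$, and use $H(DV_\eps)\le l(v')+DV_\eps\cdot v'$. This gives
\[
J(m',v')\ge\int_{\T}V_\eps(0)\,m_0'\,dx+\int_\OO\big[F(m')-f(m_\eps)m'\big].
\]
The same computation for $(m_\eps,v_\eps)$ gives
\[
J(m_\eps,v_\eps)=\int_{\T}V_\eps(0)\,m_0\,dx+\int_\OO\big[F(m_\eps)-f(m_\eps)m_\eps\big]-\eps\int_\OO V_\eps m_\eps^\nu.
\]
Since $V_\eps\ge-C$, it follows that
\begin{equation}\label{gap}
J(m',v')\ge J(m_\eps,v_\eps)+\int_\OO B(m',m_\eps)+\int_{\T}V_\eps(0)(m_0'-m_0)\,dx-C\eps\int_\OO m_\eps^\nu.
\end{equation}
The last term tends to $0$ by \eqref{absorb}. By Fatou's lemma and the convergences in the proof of Theorem~\ref{thm:main},
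\[
\liminf_{\eps\to0}J(m_\eps,v_\eps)\ge J(m,v),\qquad \liminf_{\eps\to0}\int_\OO B(m',m_\eps)\ge\int_\OO B(m',m).
\]
Taking $m_0'=m_0$, we get $J(m',v')\ge J(m,v)+\int_\OO B(m',m)$. Hence $(m,v)$ is a minimizer, and every minimizer has density $m$. Since $m>0$ a.e.\ and $l$ is strictly convex, the drift is unique too.

\emph{Step 2: a Sobolev estimate.} We follow the method of \cite{San,GM}. For $y\in\R^n$, let $(m^\pm,v^\pm)$ and $m_0^\pm$ be the translates of $(m,v)$ and $m_0$ by $\pm y$. By Assumption~\ref{as:convex}-(ii), the smoothness of $h$ and $m_0$, and \eqref{unif},
\begin{align*}
J(m^+,v^+)+J(m^-,v^-)-2J(m,v)&\le C|y|^2,\\
\Big|\int_{\T}V_\eps(0)(m_0^++m_0^--2m_0)\,dx\Big|&\le C|y|^2.
\end{align*}
We add the inequalities \eqref{gap} for the two translates and let $\eps\to0$. This gives $\int_\OO B(m^+,m)\le C|y|^2$. By \eqref{Bregman}, the function $\xi:=m^{(1+\alpha)/2}$ therefore satisfies $D\xi\in L^2(\OO)$.

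\emph{Step 3: the size of $\Sigma$.} We extend $\xi$ by zero outside $\OO$. Let $z\in\OO$ be such that
\begin{equation}\label{density}
r^{\gamma'q-n}\int_{Q_r(z)}|D\xi|^2\to0\quad\text{as }r\to0,
\end{equation}
and set $e(r):=r^{\gamma'q-n-2}\int_{Q_r(z)}\xi^2$. For $\lambda\in(0,1)$, Poincar\'e's inequality gives, for a.e.\ time and for concentric balls,
\[
\int_{B_{\lambda r}}\xi^2\,dx\le C\lambda^n\int_{B_r}\xi^2\,dx+Cr^2\int_{B_r}|D\xi|^2\,dx.
\]
Integrating in time, we obtain
\[
e(\lambda r)\le C\lambda^{\gamma'q-2}e(r)+C_\lambda\,r^{\gamma'q-n}\int_{Q_r(z)}|D\xi|^2.
\]
Since $\gamma'q>2$, we can fix $\lambda$ with $C\lambda^{\gamma'q-2}\le1/2$. Iterating and using \eqref{density}, we find that $e(r)\to0$. By \eqref{holder}, $z\notin\Sigma$. Thus \eqref{density} fails at every point of $\Sigma$, and Lemma~\ref{lem:cover} with $\ell=n-\gamma'q$ completes the proof.
\end{proof}

\subsection{The Optimal Feedback}

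Finally, we show that the controlled state does not see the singular set. We put $v:=0$ on $\Sigma$.

\begin{theorem}\label{thm:feedback}
Under Assumptions~\ref{as:l}--\ref{as:data}, the equation
\begin{equation}\label{SDE}
dX_s=v(s,X_s)\,ds+\sqrt2\,dw_s,\qquad X_0\text{ with density }m_0,
\end{equation}
has a pathwise unique strong solution. The law of $X_s$ is $m(s)$, and almost surely $(s,X_s)\notin\Sigma$ for all $s\in[0,T]$. If Assumption~\ref{as:convex} also holds, then the control $v_s=D_pH(s,X_s,DV(s,X_s))$ minimizes \eqref{cost0}.
\end{theorem}

\begin{proof}
Let $Y_s:=X_0+\sqrt2w_s$. Its density is bounded by $\|m_0\|_\infty$ at all times. If the graph of $Y$ meets $Q_r(t,x)$, then, by the strong Markov property, $Y_{t+r^2}\in B_{2r}(x)$ with conditional probability at least $C^{-1}$. Hence the graph meets $Q_r(t,x)$ with probability at most $Cr^n$. Since $\PP^n(\Sigma)=0$, it almost surely avoids $\Sigma$.

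The superposition principle \cite{Tre} states that a weakly continuous probability solution of the FP equation with $\int m|v|<\infty$ is the flow of marginal laws of a weak solution $X$ of \eqref{SDE}. Since $\gamma'\ge2$, this solution satisfies
\[
\mathbb E\int_0^T|v(s,X_s)|^2ds=\int_\OO m|v|^2<\infty.
\]
Square integrability of the drift implies that the law of $X$ is absolutely continuous with respect to that of $Y$ \cite[Chapter 7]{LS}. Therefore the graph of $X$ almost surely avoids $\Sigma$. Both sets are compact, so they are at a positive distance.

Let $v^k:=v\,\mathbf 1_{\{\operatorname{dist}(\cdot,\Sigma)>1/k\}}$, which is bounded by Theorem~\ref{thm:main}-(ii). By Veretennikov's theorem \cite{Ver}, equation \eqref{SDE} with the bounded measurable drift $v^k$ has a pathwise unique strong solution $X^k$. Every solution of \eqref{SDE} agrees with $X^k$ until its graph comes within distance $1/k$ of $\Sigma$. For the weak solution above, it follows that almost surely $X=X^k$ for all large $k$. Thus $X$ is an adapted functional of $(X_0,w)$, and every solution with the same $(X_0,w)$ coincides with it.

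The cost \eqref{cost0} of this control equals $J(m,v)$. Under Assumption~\ref{as:convex}, it is minimal by Theorem~\ref{thm:convex} and the last paragraph of Section~\ref{sec:problem}.
\end{proof}

\end{document}
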